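\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\term}[1]{{\bf #1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{A Finite Form of the Sullivan Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=\ZZ/p$ act on an $n$-dimensional complex $X$, and let $F_N(X)$ be the space of equivariant maps to $X$ from the $N$th stage of $EG$. The generalized Sullivan conjecture describes the limit of this tower after $p$-completion. We give a rate of convergence: a cohomology class of order $r$ on $F_d(X)$ that vanishes on the fixed set already vanishes on $F_N(X)$ for $N>prn+d$. The proof applies Smith theory directly to a mapping space. In the limit it yields the Sullivan conjecture with no use of the Steenrod algebra or of the Segal conjecture. We also show that every map from the $N$th stage of $B\ZZ/p$ to an $n$-dimensional complex is stably trivial on stage $N-pn$.
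\end{abstract}

\maketitle

\section*{Introduction}

Let $G=\ZZ/p$. Miller \cite{Miller} proved that $\map_*(BG,K)$ is weakly contractible for every finite-dimensional complex $K$. The generalized Sullivan conjecture says that the fixed set of a finite $G$-complex agrees with its homotopy fixed set, once both spaces are $p$-completed. It was proved by Carlsson \cite{Carlsson}, Lannes \cite{Lannes} and Dwyer--Miller--Neisendorfer \cite{DMN}. These proofs depend either on the homological algebra of unstable modules over the Steenrod algebra or on the Segal conjecture. Strom \cite{Strom} reduced Miller's theorem, by homotopy theory alone, to the case of odd spheres, for which he still needed the injectivity of $H^*(BG)$. Recently Burklund and Subramanian \cite{BS} gave a short derivation of the nilpotent case of the generalized conjecture from the Segal conjecture, of which Nikolaus \cite{Nikolaus} has given a new proof.

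All of these theorems concern maps defined on the whole of $BG$ or $EG$. We ask how much of $EG$ is needed. Let $E_N$ be the join of $N+1$ copies of $G$ and let $B_N=E_N/G$. For $p=2$ these are the antipodal sphere $S^N$ and $\mathbb{R}P^N$. A $G$-space $X$ determines a tower
\[
X^G\longrightarrow\cdots\longrightarrow F_N(X)\longrightarrow F_{N-1}(X)\longrightarrow\cdots\longrightarrow F_0(X)=X,
\]
where $F_N(X)=\map^G(E_N,X)$ and $X^G$ is the subspace of constant maps. The limit of the tower is $X^{hG}$.

Roughly, a mod $p$ cohomology class on a mapping space has \emph{order at most $r$} if it is represented by a sum of cochains, each of which examines the value of a map at no more than $r$ points. The precise definition is in Section \ref{sec:defs}.

\begin{thm}\label{thm:main}
Let $X$ be a $G$-complex of dimension at most $n$. Let $n,r\geq 1$ and $d\geq 0$, and suppose that
\[
N\geq prn+d+1 .
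\]
\begin{enumerate}
\item Every class in $H^*(X^G;\FF_p)$ extends to $F_N(X)$.
\item If $\alpha\in H^*(F_d(X);\FF_p)$ has order at most $r$ and vanishes on $X^G$, then $\alpha$ vanishes on $F_N(X)$.
\end{enumerate}
\end{thm}

The theorem involves no completion and no hypothesis on fundamental groups, and the bound does not depend on the number of cells of $X$. For targets with finitely many homotopy groups, all finite $p$-groups, every class has finite order. This turns Theorem \ref{thm:main} into a statement about homotopy classes.

\begin{thm}\label{thm:htpy}
Let $X$ be a simply-connected finite $G$-complex of dimension at most $n$, where $n\geq1$, and let $d\geq 2$.
\begin{enumerate}
\item There is an integer $r$, depending only on $d$ and on the Postnikov section $P_dX$ with its action, with the following property. If $N\geq prn+d+2$, then the restriction to $E_d$ of every $G$-map $E_N\to X$ is $G$-homotopic to a constant map.
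\item Suppose that the action is trivial, and let $t\geq0$. There is an integer $r$, depending only on $p$, $d$, $t$ and $P_{d+t}X$, with the following property. If $N\geq prn+d+2$, then every pointed map $\Sigma^tB_N\to X$ is trivial on $\Sigma^tB_d$.
\end{enumerate}
\end{thm}

If we ask only for stable triviality, a related argument gives a bound that depends on nothing but the dimension.

\begin{thm}\label{thm:stable}
Let $K$ be a connected CW complex of dimension at most $n$, where $n\geq1$, and let $N>pn$. Then the restriction to $B_{N-pn}$ of every map $B_N\to K$ is stably trivial.
\end{thm}

The identity map of $B_n$ shows that $pn$ cannot be replaced by a number less than $n$.

The idea behind Theorem \ref{thm:main} is as follows. The space $F_d(X)$ is the fixed set of the conjugation action on $\map(E_d,X)$. A class of order $r$ sees this $G$-space only through complexes of dimension $prn$, so Smith theory applies to it. The decomposition $E_{d+c+1}=E_d*E_c$ then gives an equivariant homotopy, parametrized by $E_c$, from $F_{d+c+1}(X)$ into the constant maps.

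Letting $N$ tend to infinity recovers Miller's theorem and the generalized Sullivan conjecture for $G$. The main input from elsewhere is the convergence of the Eilenberg--Moore spectral sequence. In particular, the algebraic step can be removed from Strom's proof.

The ingredients are classical. Localization in equivariant cohomology is due to Smith and Borel. It was used to recover $H^*(X^G)$ by Dwyer and Wilkerson \cite{DW}, and the cochain algebra of $X^G$ in \cite{BS}. Our model for the cochains of a mapping space is Anderson's \cite{Anderson}. Its filtration by the number of points goes back to Bendersky--Gitler \cite{BG} and Arone \cite{Arone}. In degree zero, classes of finite order are a version of Podkorytov's invariants of finite degree \cite{Pod2}. Proposition \ref{prop:conv} is a form of known convergence theorems \cite{Anderson,Shipley,Pod1,Pod2}. To our knowledge, Theorems \ref{thm:main}--\ref{thm:stable} and this route to the Sullivan conjecture are new.

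After some preliminaries, we develop Smith theory for classes of finite order in Section 2, and we prove Theorems \ref{thm:main} and \ref{thm:htpy} in Section 3. In Section 4 we pass to the limit, show that the product $rn$ in the key estimate cannot be avoided, and say what remains open. Theorem \ref{thm:stable} is proved in an appendix.

\section{Preliminaries}

\subsection{Notation}

Cohomology and cochains have coefficients in $\FF_p$ unless others are shown, and $C^*$ denotes normalized cochains. A \term{$G$-complex} is a $G$-CW complex. Basepoints are fixed, and $G$ acts on mapping spaces by conjugation.

The space $E_N$ is the realization of a finite free $G$-simplicial set of dimension $N$. It is $(N-1)$-connected, and the inclusion $E_{N-1}\to E_N$ is nonequivariantly null-homotopic. For each $c\geq0$ we fix a generator $w_c\in H^c(BG)\cong\FF_p$. The map $B_N\to BG$ is $N$-connected, so $w_c$ is nonzero on $B_N$ whenever $c\leq N$.

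\subsection{Equivariant Cohomology}

For a bounded-below cochain complex $C$ of $\FF_p[G]$-modules, let $H^*_G(C)$ be the hypercohomology of $G$ with coefficients in $C$. When $C=C^*(Z)$, this is the Borel cohomology $H_G^*(Z)$. If $G$ acts trivially on $C$, there is a natural isomorphism $H_G^*(C)\cong H^*(BG)\otimes H^*(C)$. We need only the simplest fact from Smith theory.

\begin{lem}\label{lem:smith}
If $Z$ is a $G$-complex of dimension at most $m$, then $H_G^i(Z,Z^G)=0$ for $i>m$.
\end{lem}

\begin{proof}
The action is free away from $Z^G$, so this group is $H^i(Z/G,Z^G)$.
\end{proof}

\subsection{$p$-Finite Spaces}

A space is \term{$p$-finite} if it has finitely many components, and each component has finitely many nontrivial homotopy groups, all of them finite $p$-groups. Such spaces have finite type and are closed under homotopy pullbacks. We use the following convergence theorem. The first case is due to Eilenberg and Moore and the second to Dwyer \cite{Dwyer}; see also \cite[\S1.1]{Lurie}.

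\begin{thm}\label{thm:EM}
Let $A\to B\gets C$ be maps of spaces of finite type, one of which is a fibration. Suppose either that $B$ is simply-connected or that $A$, $B$ and $C$ are $p$-finite. Then the natural map from the direct-sum total complex of the simplicial cochain complex $[j]\mapsto C^*(A\times B^j\times C)$ to $C^*(A\times_BC)$ is a quasi-isomorphism.
\end{thm}

The next lemma says that $p$-finite spaces detect the homotopy classes that concern us.

\begin{lem}\label{lem:approx}
Let $X$ be a simply-connected finite $G$-complex and let $d\geq2$.
\begin{enumerate}[(a)]
\item There are a $p$-finite $G$-space $Y$, depending only on $d$ and the $G$-space $P_dX$, and a $G$-map $X\to Y$ with the following property. Two $G$-maps $E_{d+1}\to X$ that become $G$-homotopic in $Y$ have $G$-homotopic restrictions to $E_d$.
\item Suppose that the action is trivial, and let $t\geq0$. There are a pointed $p$-finite space $Y$, depending only on $p$, $d$, $t$ and $P_{d+t}X$, and a pointed map $X\to Y$ with the following property. A pointed map $\Sigma^tB_{d+1}\to X$ that becomes trivial in $Y$ is trivial on $\Sigma^tB_d$.
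\end{enumerate}
\end{lem}

\begin{proof}
Put $m=d$ in case (a) and $m=d+t$ in case (b), and let $P=P_mX$. Let $\{R_sP\}$ be the Bousfield--Kan $\FF_p$-tower \cite{BK}, and put $Y_s=P_mR_sP$. These constructions are functorial, so $\{Y_s\}$ is a tower of $p$-finite $G$-spaces under $X$. Its homotopy limit is the $p$-completion $\widehat P$, whose homotopy groups are $\pi_iP\otimes\ZZ_p$.

Let $\Phi$ be the homotopy fiber of $X\to\widehat P$. It is connected and simple. For a finitely generated abelian group $A$, the kernel and cokernel of $A\to A\otimes\ZZ_p$ are uniquely $p$-divisible. Hence $\pi_i\Phi$ is uniquely $p$-divisible for $i\leq m$.

Consider case (a). The groups $H^i(B_{d+1};\pi_i\widehat P)=H^i(G;\pi_i\widehat P)$ are finite for $2\leq i\leq d$, so the set $[E_{d+1},\widehat P]^G$ is finite. The spaces $F_{d+1}(Y_s)$ have finite fundamental groups, so by the Milnor sequence this set injects into $\lim_s[E_{d+1},Y_s]^G$. It therefore injects into $[E_{d+1},Y_s]^G$ for some $s$. Take $Y=Y_s$.

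Two maps that become $G$-homotopic in $Y$ are then $G$-homotopic in $\widehat P$. The obstructions to lifting the homotopy to $X$ over $E_d\times I$, relative to its ends, lie in the groups
\[
H^i(B_{d+1};\pi_i\Phi)=H^i(G;\pi_i\Phi),\qquad 1\leq i\leq d,
\]
and these vanish.

Case (b) is the same argument for pointed maps. It uses the isomorphisms $\widetilde H^i(\Sigma^tB_{d+1};A)\cong\widetilde H^{i-t}(BG;A)$ for $i\leq d+t$.
\end{proof}

\section{Classes of Finite Order}

\subsection{Basic Definitions}\label{sec:defs}

Let $W$ be a finite pointed $G$-simplicial set and $X$ a pointed $G$-space. Write
\[
M(W,X)=\map_*(|W|,X).
\]
Let $X^{W_q}$ be the $G$-space of pointed functions $W_q\to X$. It is the product of the $G$-spaces $X^O=\map(O,X)$, where $O$ runs over the orbits in $W_q-\{*\}$. For a set $J$ of such orbits, put $X_J=\prod_{O\in J}X^O$. Define subcomplexes
\[
L_r^q\subseteq C^*(X^{W_q})
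\qquad\mbox{and}\qquad
\Lambda_r^q\subseteq C^*\big((X^{W_q})^G\big)
\]
as the sums, over all $J$ with $|J|\leq r$, of the images of $C^*(X_J)$ and $C^*(X_J^G)$ under the projections. We allow $r=\infty$.

A simplicial operator carries $r$ orbits into at most $r$ orbits and the basepoint. So $L_r^\bullet$ and $\Lambda_r^\bullet$ are simplicial cochain complexes. Let $L_r(W,X)$ and $\Lambda_r(W,X)$ be the direct-sum total complexes of their normalizations. A $j$-cochain in simplicial degree $q$ has total degree $j-q$. The group $G$ acts on $L_r$, and it acts trivially on $\Lambda_r$.

Evaluation gives maps $\Delta^q\times M(W,X)\to X^{W_q}$. Pull a cochain back along this map, and take its slant product with the fundamental simplex of $\Delta^q$, using the shuffle map. By naturality we obtain a commutative square of equivariant chain maps
\begin{equation}\label{eq:square}
\begin{array}{ccc}
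L_r(W,X)&\xrightarrow{\ \ev\ }&C^*(M(W,X))\\
\big\downarrow&&\big\downarrow\\
\Lambda_r(W,X)&\xrightarrow{\ \ev\ }&C^*(M(W,X)^G),
\end{array}
\end{equation}
in which the vertical maps are restrictions.

A class in $H^*(M(W,X)^G)$ has \term{order at most $r$} if it is in the image of $H^*(\Lambda_r(W,X))$. This property is preserved by pulling back along pointed $G$-maps $X'\to X$.

If $X$ is unpointed, then $F_d(X)$ is a union of components of $M(E_{d+},X_+)^G$. A class on $F_d(X)$ has order at most $r$ if it is the restriction of a class of order at most $r$ on that space. When $X$ does have a basepoint, the map $X_+\to X$ shows that this includes all classes of order at most $r$ on $M(E_{d+},X)^G=F_d(X)$.

Let $Z_J$ be the smash product of the singular complexes of the spaces $X^O$ with $O\in J$. In particular $Z_\varnothing=S^0$.

\begin{lem}\label{lem:pieces}
\begin{enumerate}[(a)]
\item There are equivariant decompositions, compatible with restriction,
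\[
L_r^q=\bigoplus_{|J|\leq r}\widetilde C^*(Z_J)
\qquad\mbox{and}\qquad
\Lambda_r^q=\bigoplus_{|J|\leq r}\widetilde C^*(Z_J^G).
\]
\item The normalizations of $L_r^\bullet$ and $\Lambda_r^\bullet$ vanish in simplicial degrees $q>r\dim W$.
\end{enumerate}
\end{lem}

\begin{proof}
For each orbit $O$, replacing the $O$-coordinate by the basepoint is an equivariant idempotent self-map of $X^{W_q}$. These idempotents commute, so they split the cochains of $X^{W_q}$ and of its fixed set. Consider the summand on which the idempotents with $O\in J$ act as zero and the others act as the identity. It is $\widetilde C^*(Z_J)$ in the first case and $\widetilde C^*(Z_J^G)$ in the second. This gives (a).

A $q$-simplex of $W$ lies in the image of the degeneracy $s_i$ for all but at most $\dim W$ of the indices $0\leq i<q$. The exceptional indices are the same throughout an orbit. So if $q>r\dim W$, any $r$ orbits lie in the image of a single $s_i$. Every cochain that depends only on those orbits is then degenerate, which proves (b).
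\end{proof}

In particular, $L_r(W,X)$ and $\Lambda_r(W,X)$ are bounded below when $r$ is finite.

\subsection{Convergence}

\begin{prop}\label{prop:conv}
Suppose that $G$ acts freely on $W$ away from the basepoint, and let $Y$ be a pointed $G$-space.
\begin{enumerate}[(a)]
\item If $Y$ is $p$-finite, then every class in $H^*(M(W,Y)^G)$ has finite order.
\item If $Y$ has finite type and is $k$-connected with $k\geq\max(1,\dim W)$, then every class in $H^a(M(W,Y)^G)$ has order at most $\lfloor a/(k+1-\dim W)\rfloor$.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that in both cases
\[
\ev:\Lambda_\infty(W,Y)\longrightarrow C^*(M(W,Y)^G)
\]
is a quasi-isomorphism. The source is obtained by applying a functor of pointed $G$-sets to $W$ in each degree. So it is invariant under simplicial $G$-homotopy equivalences of $W$, as is the target. We use induction on $m=\dim W$. For $m=0$ the map is an isomorphism.

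For $m>0$, write $W=W'\cup_UD$. Here $W'$ is the $(m-1)$-skeleton, $D$ is a finite wedge of copies of $(G\times\Delta^m)_+$, and $U$ is the corresponding wedge of copies of $(G\times\partial\Delta^m)_+$. The bar construction
\[
W(j)=W'\vee U^{\vee j}\vee D
\]
is a simplicial object augmented to $W$. Taking direct-sum total complexes over $j$ gives a commutative square
\[
\begin{array}{ccc}
\mathrm{Tot}_j\,\Lambda_\infty(W(j),Y)&\longrightarrow&\mathrm{Tot}_j\,C^*(M(W(j),Y)^G)\\
\big\downarrow&&\big\downarrow\\
\Lambda_\infty(W,Y)&\longrightarrow&C^*(M(W,Y)^G).
\end{array}
\]
Such totalizations preserve degreewise quasi-isomorphisms. We check that three sides of the square are quasi-isomorphisms.

Each $W(j)$ is simplicially $G$-homotopy equivalent to a complex of dimension less than $m$, so induction applies to the top map. In each degree $q$, the $G$-set $U_q$ is a wedge summand of $D_q$. Thus $W(\bullet)_q\to W_q$ has an extra degeneracy, which settles the left map. For the right map, apply Theorem \ref{thm:EM} to
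\[
M(W',Y)^G\longrightarrow M(U,Y)^G\longleftarrow M(D,Y)^G .
\]
In case (a) these spaces are $p$-finite. In case (b) they have finite type, and the middle one is a product of copies of the simply-connected space $\map(S^{m-1},Y)$. It follows that the bottom map is a quasi-isomorphism.

Since $\Lambda_\infty$ is the union of the $\Lambda_r$, part (a) follows.

For (b), freeness implies that $Z_J^G$ is the $|J|$-fold smash power of the singular complex of $Y$. By Lemma \ref{lem:pieces}, the cohomology of $\Lambda_j/\Lambda_{j-1}$ therefore vanishes in degrees less than $j(k+1)-j\dim W$. Hence $H^a(\Lambda_r)\to H^a(\Lambda_\infty)$ is onto as soon as $(r+1)(k+1-\dim W)>a$.
\end{proof}

\subsection{Smith Theory for Mapping Spaces}

The space $M(W,X)$ is usually infinite-dimensional. The next theorem says that, for classes of order $r$, it behaves like a $G$-complex of dimension $prn$.

\begin{thm}\label{thm:extend}
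Let $W$ be a finite pointed $G$-simplicial set, let $X$ be a pointed $G$-complex of dimension at most $n$, and write $M=M(W,X)$. Suppose that $\alpha\in H^a(M^G)$ has order at most $r$. If $c\geq0$ and $a+c\geq prn$, then
\[
w_c\otimes\alpha\in H_G^{a+c}(M^G)
\]
is the restriction of a class in $H_G^{a+c}(M)$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:pieces}(a), the restriction $L_r^q\to\Lambda_r^q$ is onto, with kernel
\[
K^q=\bigoplus_{|J|\leq r}C^*(Z_J,Z_J^G).
\]
The space $X$ is equivariantly homotopy equivalent to a $G$-simplicial set of dimension at most $n$, and each orbit has at most $p$ elements. So $Z_J$ is equivariantly weakly equivalent to a $G$-simplicial set of dimension at most $p|J|n$. Lemma \ref{lem:smith} now gives $H_G^i(K^q)=0$ for $i>prn$. The same holds for the normalized term in simplicial degree $q$, which is an equivariant direct summand of $K^q$.

Let $K$ be the kernel of $L_r(W,X)\to\Lambda_r(W,X)$. By Lemma \ref{lem:pieces}(b), it has a finite filtration whose quotients are these normalized terms, with degrees lowered by $q\geq0$. Hence $H_G^i(K)=0$ for $i>prn$, and so
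\[
H_G^i(L_r(W,X))\longrightarrow H_G^i(\Lambda_r(W,X))
\]
is onto for $i\geq prn$.

Choose $\lambda\in H^a(\Lambda_r(W,X))$ with $\ev(\lambda)=\alpha$. Lift $w_c\otimes\lambda$ to $H_G^{a+c}(L_r(W,X))$ and apply $\ev$. By the square \eqref{eq:square}, the resulting class restricts to $w_c\otimes\alpha$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:htpy}}

The geometric step is the following lemma. For a $G$-space $Z$, we regard $Z$ as the $G$-subspace of constant maps in $\map(E_d,Z)$. Recall that the fixed set of $\map(E_d,Z)$ is $F_d(Z)$.

\begin{lem}\label{lem:join}
Let $Z$ be a $G$-space and let $\alpha\in H^a(F_d(Z))$. Suppose that $w_c\otimes\alpha$ extends to a class $\widetilde\alpha\in H_G^{a+c}(\map(E_d,Z))$ whose restriction to $H_G^{a+c}(Z)$ is zero. Then $\alpha$ vanishes on $F_N(Z)$ for all $N\geq d+c+1$.
\end{lem}

\begin{proof}
It suffices to treat $N=d+c+1$, so that $E_N=E_d*E_c$. Let $T=F_N(Z)$, with the trivial action. Define
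\[
h_u:E_c\times T\longrightarrow\map(E_d,Z),\qquad
h_u(y,f)(x)=f\big((1-u)x+uy\big),
\]
for $0\leq u\leq1$. Each $h_u$ is equivariant, because
\[
g\cdot f\big((1-u)g^{-1}x+uy\big)=f\big((1-u)x+u\,gy\big).
\]
The map $h_1$ takes values in the constant maps, so $h_1^*\widetilde\alpha=0$. The map $h_0$ is the projection to $T$ followed by the restriction $\rho:T\to F_d(Z)$. Therefore
\[
0=h_0^*\widetilde\alpha=w_c\otimes\rho^*\alpha
\quad\mbox{in}\quad
H_G^*(E_c\times T)=H^*(B_c)\otimes H^*(T).
\]
Since $w_c$ is nonzero on $B_c$, we conclude that $\rho^*\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (1), let $\beta\in H^b(X^G)$. By Lemma \ref{lem:smith}, the class $w_n\otimes\beta$ extends to $H_G^{n+b}(X)$. Pull the extension back along the evaluation $E_N\times F_N(X)\to X$. This gives a class in $H^*(B_N)\otimes H^*(F_N(X))$ that restricts to $w_n\otimes\beta$ on $B_N\times X^G$. Since $N\geq n$, some linear functional on $H^*(B_N)$ sends $w_n$ to $1$ and vanishes in other degrees. Applying it to the first factor gives an extension of $\beta$.

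For (2), let $\alpha$ have degree $a$ and put $c=prn$. Apply Theorem \ref{thm:extend} to $M(E_{d+},X_+)$ and restrict to the $G$-subspace $\map(E_d,X)$. We obtain an extension
\[
\widetilde\alpha\in H_G^{a+c}(\map(E_d,X))
\]
of $w_c\otimes\alpha$. On $X^G$ this class is $w_c\otimes\alpha|_{X^G}=0$. So its restriction to $X$ comes from $H_G^{a+c}(X,X^G)$. That group is zero by Lemma \ref{lem:smith}, because $a+c>n$. Lemma \ref{lem:join} completes the proof.
\end{proof}

When $X$ is sufficiently connected, Proposition \ref{prop:conv}(b) lets us eliminate the order from the statement.

\begin{cor}\label{cor:explicit}
Let $X$ be a $k$-connected finite $G$-complex of dimension at most $n$ with $X^G\neq\varnothing$. Let $a,k,n\geq1$ and $d\leq k$. If
\[
N\geq pn\left\lceil\frac{a}{k+1-d}\right\rceil+d+1,
\]
then $H_a(F_N(X);\FF_p)$ and $H_a(X^G;\FF_p)$ have the same image in $H_a(F_d(X);\FF_p)$.
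\end{cor}

\begin{proof}
By Proposition \ref{prop:conv}(b) and Theorem \ref{thm:main}(2), the two images have the same annihilator in $H^a(F_d(X))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:htpy}]
For (1), take $X\to Y$ as in Lemma \ref{lem:approx}(a). The space $F_{d+1}(Y)$ has finitely many components. By Proposition \ref{prop:conv}(a), applied to $Y_+$, there is an $r\geq1$ such that every class in $H^0(F_{d+1}(Y))$ has order at most $r$. This $r$ depends only on $Y$ and $d$.

Let $\alpha\in H^0(F_{d+1}(Y))$ be the function that is $0$ on the components meeting the image of $X^G$ and $1$ on the others. Its pullback to $F_{d+1}(X)$ has order at most $r$ and vanishes on $X^G$. By Theorem \ref{thm:main}, it vanishes on $F_N(X)$ for $N\geq prn+d+2$.

So for every $G$-map $f:E_N\to X$ there is a point $x\in X^G$ such that $f|_{E_{d+1}}$ and the constant map at $x$ become $G$-homotopic in $Y$. By the choice of $Y$, their restrictions to $E_d$ are $G$-homotopic in $X$.

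For (2), take $X\to Y$ as in Lemma \ref{lem:approx}(b), and let $W=S^t\wedge(E_{d+1})_+$. Then
\[
M(W,X)=\map(E_{d+1},\Omega^tX)
\qquad\mbox{and}\qquad
M(W,X)^G=\map(B_{d+1},\Omega^tX),
\]
and similarly for $Y$. Choose $r\geq1$ so that every class in $H^0(M(W,Y)^G)$ has order at most $r$. Consider the function on $M(W,Y)^G$ that is $0$ on the components containing constant maps and $1$ on the others. Let $\alpha$ be its pullback to $M(W,X)^G$.

Put $c=prn$. Theorem \ref{thm:extend} extends $w_c\otimes\alpha$ to a class $\widetilde\alpha\in H_G^c(M(W,X))$. The action on $Z=\Omega^tX$ is trivial, so $Z$ lies in the fixed set, and $\widetilde\alpha|_Z=w_c\otimes\alpha|_Z=0$. By Lemma \ref{lem:join}, $\alpha$ vanishes on $\map(B_N,\Omega^tX)$ for $N\geq prn+d+2$.

Thus for every pointed map $B_N\to\Omega^tX$, the induced map $B_{d+1}\to\Omega^tY$ is freely null-homotopic, and hence trivial as a pointed map. Now take adjoints and use Lemma \ref{lem:approx}(b).
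\end{proof}

\section{Discussion}

\subsection{Passing to the Limit}

We explain how the known theorems follow from the finite ones.

Let $K$ be a simply-connected finite complex. By Theorem \ref{thm:htpy}(2), the tower $\{[\Sigma^tB_N,K]\}_N$ is pro-trivial for every $t\geq0$. The Milnor sequence then shows that $\map_*(BG,K)$ is weakly contractible. For odd spheres this is the hypothesis of \cite[Theorem 1]{Strom}, which gives Miller's theorem for every finite-dimensional complex.

Next let $X$ be any finite $G$-complex. Let $\{Y_s\}$ be a tower of $p$-finite $G$-spaces under $X$ with $\colim_sH^*(Y_s)\cong H^*(X)$, that is, a model for the $p$-profinite completion of $X$. In its $p$-profinite form \cite{Morel,Lurie}, the generalized Sullivan conjecture says that
\[
\colim_s H^*(Y_s^{hG})\longrightarrow H^*(X^G)
\]
is an isomorphism. Surjectivity is proved as in Theorem \ref{thm:main}(1), since $H_G^*(X)=\colim_sH_G^*(Y_s)$.

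For injectivity, let $\alpha\in H^a(Y_s^{hG})$ vanish on $X^G$. For large $d$ we have $Y_s^{hG}\simeq F_d(Y_s)$. So by Proposition \ref{prop:conv}(a), $\alpha$ comes from some class $\lambda\in H^a(\Lambda_r(E_{d+},Y_{s+}))$ with $r\geq1$. Put $c=prn$, where $n\geq\max(1,\dim X)$.

By Lemma \ref{lem:pieces} and the K\"unneth theorem, the complexes $L_r$ and $\Lambda_r$ for $X_+$ are quasi-isomorphic to the colimits of those for the $Y_{s+}$. They are uniformly bounded below, so $H_G^*$ commutes with these colimits. After increasing $s$, the proof of Theorem \ref{thm:extend} therefore gives an extension $\widetilde\alpha$ of $w_c\otimes\alpha$ to $\map(E_d,Y_s)$.

As in the proof of Theorem \ref{thm:main}(2), the restriction of $\widetilde\alpha$ to $Y_s$ vanishes in $H_G^*(X)$. So it is zero after increasing $s$ once more. Lemma \ref{lem:join} shows that $\alpha$ is then zero on $Y_s^{hG}$.

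\subsection{Sharpness}

For loop spaces, the method gives an exact result of Borsuk--Ulam type. Here $S^V$ is the one-point compactification of a real representation $V$.

\begin{prop}\label{prop:sharp}
Let $X$ be a pointed finite $G$-complex of dimension $n\geq2$ with $X^G$ simply-connected. Let $V^G=0$ and $a\geq1$, and let $\psi:S^a\wedge S^V\to\Omega X$ be a pointed $G$-map.
\begin{enumerate}[(a)]
\item If $\dim V>a(n-2)$, then $\psi^G:S^a\to\Omega X^G$ has trivial mod $p$ Hurewicz image.
\item For every $a\geq1$ and $n\geq3$, with $n$ even if $p$ is odd, there is an example with $\dim V=a(n-2)$ in which this Hurewicz image is nonzero.
\end{enumerate}
\end{prop}

\begin{proof}
For (a), take $W=\Delta^1/\partial\Delta^1$ with the trivial action. Then $\Lambda_r(W,X)=\Lambda_r(G_+\wedge W,X^G)$. So by Proposition \ref{prop:conv}(b), every $\alpha\in H^a(\Omega X^G)$ has order at most $a$.

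For this $W$, the normalized term of $L_a^\bullet$ in degree $q\leq a$ is the reduced cochain complex of the $q$-fold smash power of $X$, which has dimension $qn$. In the proof of Theorem \ref{thm:extend} we therefore have $H_G^i(K)=0$ for $i>a(n-1)$. Thus $w_c\otimes\alpha$ extends to $H_G^*(\Omega X)$ for $c=a(n-2)$.

Since $\dim V>c$, there is a $G$-map $E_c\to S(V)$. Moving along rays from $0$ to $\infty$ gives a $G$-homotopy of maps $E_c\times S^a\to\Omega X$, from $\psi^G\circ\mathrm{pr}_2$ to the constant map. Hence $w_c\otimes(\psi^G)^*\alpha=0$ on $B_c\times S^a$, and so $(\psi^G)^*\alpha=0$.

For (b), choose $U$ with $U^G=0$ and $\dim U=n-2$, and let $X=\Sigma^2S^U\vee\Sigma^2S^U$. Let $i,j:\Sigma S^U\to\Omega X$ be adjoint to the two inclusions. The iterated equivariant Samelson product $\langle i,\langle i,\ldots\langle i,j\rangle\ldots\rangle\rangle$ with $a$ entries is a $G$-map $S^a\wedge S^{aU}\to\Omega X$. On fixed sets it is the corresponding Samelson product in $\Omega(S^2\vee S^2)$.

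By the Bott--Samelson theorem, $H_*(\Omega(S^2\vee S^2);\FF_p)$ is a tensor algebra on classes $x$ and $y$ of degree $1$. Up to sign, the Hurewicz image of our map is the graded commutator $[x,[x,\ldots[x,y]\ldots]]$. It is nonzero, because $x^{a-1}y$ occurs in it with coefficient $1$.
\end{proof}

By the argument for (a), the examples in (b) show that the conclusion of Theorem \ref{thm:extend} fails for a class of order $r$ when $c=r(n-2)-1$. So the bound $prn$ in that theorem has the correct order of growth in $r$ and in $n$.

\subsection{Questions}

The integer $r$ in Theorem \ref{thm:htpy} comes from a convergence theorem, and we have not made it explicit. In particular, we have not proved an unstable version of Theorem \ref{thm:stable}. For trivial actions, bounds linear in $n$ can presumably also be extracted from Miller's spectral sequence, although we know of no reference. The following questions remain open.

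\begin{enumerate}
\item Is there a constant $C$, depending only on $p$, such that every map from $B_N$ to an $n$-dimensional complex is trivial on $B_d$ whenever $N\geq C(n+d)$? Is there at least a bound polynomial in $n$ and $d$?
\item The factor $r$ is necessary in Theorem \ref{thm:extend}. Can the bound in Theorem \ref{thm:main} nevertheless be replaced by one that is linear in $n$, $d$ and the degree of $\alpha$?
\item What is the rate of convergence for an arbitrary finite $p$-group?
\end{enumerate}

\section{Appendix: Stable Triviality}

The proof of Theorem \ref{thm:stable} compares $K$ with $\map(G,K)=K^p$, as in the case $d=0$, $r=1$ of Theorem \ref{thm:main}. Here we work with stable maps in place of cohomology classes.

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $f:B_N\to K$. First we reduce to the case in which $K$ has trivial $1$-skeleton. Suppose that $\pi_1(f)$ is nontrivial. Then $f$ lifts to an $n$-dimensional covering space $K'$ with fundamental group $G$, and the map $B_N\to BG$ factors through $K'$ up to homotopy. This is impossible, since $w_N$ is nonzero on $B_N$ and $N>n$.

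So $f$ lifts to the universal cover, and we may take $K$ to be a simply-connected simplicial set of dimension at most $n$. The map collapsing its $1$-skeleton has a left homotopy inverse. We may therefore assume that the $1$-skeleton is a point.

Let $Q=K^p/K$ be the cofiber of the diagonal, where $G$ permutes the factors cyclically. Apart from its basepoint, $Q$ has only free cells, and they lie in dimensions $2,\ldots,pn$. Write $Q_j$ for its $j$-skeleton.

For a spectrum $U$ with $G$-action, put
\[
U(m)=\pi_0\,\map(\Sigma^\infty E_{m+},U)^{hG}.
\]
This functor of $U$ takes cofiber sequences to exact sequences. The map $f$ defines a class
\[
[f]\in(\Sigma^\infty K)(N)=[\Sigma^\infty B_{N+},\Sigma^\infty K].
\]
Equivariant maps $E_{N-1}\to K^p$ are the same as ordinary maps $E_{N-1}\to K$, and $E_{N-1}\to E_N$ is null-homotopic. So the image of $[f]$ in $(\Sigma^\infty K^p)(N-1)$ is zero. Hence the restriction of $[f]$ to $B_{N-1}$ lifts to a class
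\[
u\in(\Sigma^{-1}\Sigma^\infty Q)(N-1).
\]

For $2\leq j\leq pn$, the spectrum $U_j=\Sigma^{-1}\Sigma^\infty(Q_j/Q_{j-1})$ has the form $G_+\wedge S_j$, where $S_j$ is a wedge of $(j-1)$-spheres. Induction and coinduction agree for spectra, so $U_j(m)=[\Sigma^\infty E_{m+},S_j]$. The restriction $U_j(m)\to U_j(m-1)$ therefore factors through $\pi_0S_j=0$.

It follows that a class on $E_m$ coming from $Q_j$ restricts to a class on $E_{m-1}$ coming from $Q_{j-1}$. After $pn-1$ such steps we reach $Q_1=*$. Thus $u$ restricts to zero on $E_{N-pn}$, and so $[f]$ restricts to zero on $B_{N-pn}$.
\end{proof}

\end{document}
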